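\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Mt}{\widetilde{\mathcal{M}}}
\newcommand{\MD}{\mathcal{M}^{\Delta}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\D}{\,\mathrm{d}}

\begin{document}

\title{The almost uniform multiplicative ergodic theorem\\ for von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The strong law of large numbers for stationary products of matrices is Oseledets' multiplicative ergodic theorem. We prove this theorem for von Neumann algebras with a trace, with almost uniform convergence in the place of almost sure convergence. Let $\tau$ be a finite trace, let $\alpha$ be a trace preserving endomorphism, and let $T$ be an affiliated operator with $\tau(\ln^+|T|)<\infty$. We show that $|\alpha^{n-1}(T)\cdots\alpha(T)T|^{1/n}$ converges almost uniformly, and that every vector in an essentially dense subspace has an exact exponential growth rate. No boundedness, invertibility or freeness is assumed, and the moment condition is optimal. For the powers of one operator the limit distribution is the radial part of the Brown measure. This answers a question of U. Haagerup and S. M\"oller, and proves a conjecture of K. Dykema, F. Sukochev and D. Zanin and two conjectures of L. Bowen, B. Hayes and Y. Lin. For semifinite traces the theorem holds above the essential growth rate. The proof rests on a maximal ergodic inequality for products, which comes from an identity for Fuglede--Kadison determinants.
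\end{abstract}

\section{Introduction}

For a stationary sequence of positive random variables with integrable logarithm, Birkhoff's theorem gives almost sure convergence of the geometric means. For matrices the logarithm no longer turns products into sums, and the almost sure convergence of $|A_n\cdots A_1|^{1/n}$ is a result in its own right: the multiplicative ergodic theorem of V. I. Oseledets \cite{Ose}, which D. Ruelle extended to compact operators in \cite{Rue}.

The same problem can be posed in a von Neumann algebra $\M$ with a trace $\tau$, where the limit may have continuous spectrum. For products of free operators the limit distribution was determined by G. H. Tucci \cite{Tuc} and, without boundedness, by U. Haagerup and S. M\"oller \cite{HM}. For the powers of a bounded operator one has the following theorem of U. Haagerup and H. Schultz.

\begin{theorem}[{\cite[Theorem 8.1]{HS09}}]\label{thm_HS}
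Let $T$ be an element of a $\mathrm{II}_1$-factor. Then $|T^n|^{1/n}$ converges in the strong operator topology, and the distribution of the limit is the image of the Brown measure $\mu_T$ under $z\mapsto|z|$.
\end{theorem}

The Brown measure is defined for every affiliated operator $T$ with $\tau(\ln^+|T|)<\infty$, see \cite{HS07}. Haagerup and M\"oller deduced from their law of large numbers that the convergence in distribution in Theorem \ref{thm_HS} persists for the $R$-diagonal operators in this class, and they asked whether it holds in the whole class \cite[end of Section 3]{HM}. Even the case $\mu_T=\delta_0$ is stated as a conjecture by K. Dykema, F. Sukochev and D. Zanin in \cite[Section 2.4]{DSZ}. For algebras of type I, convergence in measure was proved by S. Nayak and R. Shekhawat \cite{NS25}.

For random products, L. Bowen, B. Hayes and Y. Lin \cite{BHL} used the theorem of A. Karlsson and G. Margulis \cite{KM} to prove that $\frac1n\ln|A_n\cdots A_1|$ converges almost surely in $L^2(\M,\tau)$, provided that the factors are invertible and $\|\ln|A_1|\|_2$ is integrable. With respect to $\tau$, this result and Theorem \ref{thm_HS} are mean ergodic theorems. Accordingly, both papers describe the growth of a vector $\xi$ only after replacing it by a suitable sequence $\xi_n\to\xi$. Bowen, Hayes and Lin conjectured that for finite $\tau$ the convergence is almost uniform, and that the true growth rates exist on an essentially dense subspace \cite[Conjectures 1 and 2]{BHL}. They proved the second statement with $\liminf$ in the place of $\lim$.

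We settle these four problems by one theorem. Throughout, $\M$ is a von Neumann algebra on a Hilbert space $\Hs$ with a normal faithful semifinite trace $\tau$, and $\Mt$ is the $*$-algebra of $\tau$-measurable operators. For $T\in\Mt$ and $t>0$ put
\[
\sigma_t(T)=\inf\{\|Te\| : e\in\M\text{ a projection},\ \tau(1-e)\le t\},\qquad
\sigma_\infty(T)=\lim_{t\to\infty}\sigma_t(T),
\]
and $\ell(T)=\tau(\ln^+|T|)$. We let $\MD$ be the set of $T\in\Mt$ with $\ell(T/c)<\infty$ for some $c>0$. A sequence $(a_n)$ in $\Mt$ converges \emph{almost uniformly} (a.u.) to $a$ if for each $\varepsilon>0$ there is a projection $e\in\M$ with $\tau(1-e)<\varepsilon$ and $\|(a_n-a)e\|\to0$. On a probability space this is almost sure convergence, by Egorov's theorem. A subspace of $\Hs$ is \emph{essentially dense} if it contains $e\Hs$ for projections $e\in\M$ with $\tau(1-e)$ arbitrarily small.

Let $\alpha$ be a unital normal $*$-endomorphism of $\M$ with $\tau\circ\alpha=\tau$, extended to $\Mt$, and write
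\[
T_n=\alpha^{n-1}(T)\cdots\alpha(T)\,T .
\]

\begin{theorem}\label{thm_main}
Let $T\in\MD$ and put $\kappa=\lim_n\sigma_\infty(T_n)^{1/n}$, so that $\kappa=0$ if $\tau$ is finite. There is a positive operator $\Lambda\in\MD$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $\max(|T_n|^{1/n},\kappa)\to\Lambda$ almost uniformly.
\item For all non-zero $\xi$ in an essentially dense subspace of $\Hs$,
\[
\lim_{n\to\infty}\max\bigl(\|T_n\xi\|^{1/n},\kappa\bigr)=\lim_{n\to\infty}\|\Lambda^n\xi\|^{1/n}.
\]
\item For $r>\kappa$ the projection $P_r=1_{[0,r]}(\Lambda)$ satisfies $\tau(1-P_r)<\infty$ and $TP_r=\alpha(P_r)TP_r$.
\item If $\tau(1)=1$ and $\alpha=\mathrm{id}$, then $\tau(P_r)=\mu_T(\{z:|z|\le r\})$ for all $r>0$.
\end{enumerate}
\end{theorem}

Thus for a finite trace $|T_n|^{1/n}$ converges almost uniformly as soon as $\tau(\ln^+|T|)<\infty$. The projection $e$ is needed on one side only. In this respect products behave better than sums: the ergodic averages of an element of $L^1(\M,\tau)$ converge after cutting down on both sides \cite{Yea}, but they need not converge almost uniformly \cite{HR}. Behind Theorem \ref{thm_main} lies the following maximal inequality.

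\begin{theorem}\label{thm_max}
Let $T\in\Mt$ with $\ell(T)<\infty$, and let $\lambda>1$. There is a projection $p\in\M$ such that
\[
\tau(1-p)\le\frac{2\,\tau(\ln^+|T|)}{\ln\lambda}
\qquad\text{and}\qquad
\|T_np\|\le\sqrt{1+\lambda}\;\lambda^n\quad\text{for all }n\ge1 .
\]
\end{theorem}

The only substantial input in the proof of convergence is the multiplicativity of the Fuglede--Kadison determinant. We use neither \cite{HS09} nor \cite{BHL}, so we also obtain a proof of Theorem \ref{thm_HS} without free probability or ultrapowers.

Section \ref{sec_prelim} collects what we need about determinants and almost uniform growth rates. Theorems \ref{thm_main} and \ref{thm_max} are proved in Section \ref{sec_proof}, which ends with the problems from \cite{HM} and \cite{DSZ}. In Section \ref{sec_further} we treat random products, prove the two conjectures from \cite{BHL} and construct the Oseledets splitting. The examples in Section \ref{sec_examples} show that the results are sharp.

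\section{Preliminaries}\label{sec_prelim}

Sums and products are taken in $\Mt$, and $\|a\|=\infty$ if $a$ is unbounded. We use the following properties of the generalized singular numbers from \cite[Sections 2 and 3]{FK} without further comment. We have $\sigma_t(T)=\sigma_t(T^*)$ and $\sigma_t(aTb)\le\|a\|\|b\|\sigma_t(T)$, as well as
\[
\sigma_{t+t'}(S+T)\le\sigma_t(S)+\sigma_{t'}(T),\qquad \sigma_{t+t'}(ST)\le\sigma_t(S)\sigma_{t'}(T).
\]
If $0\le S\le T$, then $\sigma_t(S)\le\sigma_t(T)$. If $g$ is continuous and increasing with $g(0)=0$, then $\tau(g(|T|))=\int_0^\infty g(\sigma_t(T))\D t$. If $a_n\to a$ in measure, in particular if $a_n\to a$ a.u., then $\sigma_t(a)\le\liminf_n\sigma_t(a_n)$.

It follows that $T\in\MD$ if and only if $\int_0^1\ln^+\sigma_t(T)\D t<\infty$, and that $\MD$ is a $*$-algebra. For $T\in\MD$ the number $\ell(T/c)$ is finite whenever $c>\sigma_\infty(T)$, and it tends to $0$ as $c\to\infty$. Moreover $\sigma_\infty$ is submultiplicative, so the limit $\kappa$ in Theorem \ref{thm_main} exists and is at most $\sigma_\infty(T)$. For $\alpha=\mathrm{id}$ we denote it by $\kappa(T)$.

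\begin{definition}[{\cite[Theorem 2.7]{HS07}}]
Let $\tau(1)=1$ and $T\in\MD$, and put $L(T)=\tau(\ln|T|)\in[-\infty,\infty)$. The \emph{Brown measure} $\mu_T$ is the unique probability measure on $\mathbb{C}$ which integrates $\ln^+|z|$ and satisfies $L(T-w)=\int\ln|z-w|\D\mu_T(z)$ for all $w\in\mathbb{C}$.
\end{definition}

\begin{lemma}[{\cite[Propositions 2.5, 2.14--2.16, 2.24 and Lemma 2.20]{HS07}}]\label{lem_HS}
Let $\tau(1)=1$ and $S,T\in\MD$.
\begin{enumerate}[\rm(a)]
\item $L(ST)=L(S)+L(T)$.
\item For $c>0$ and $n\ge1$, the measure $\mu_{cT^n}$ is the image of $\mu_T$ under $z\mapsto cz^n$. If $T$ is invertible in $\MD$, this also holds for $n=-1$.
\item $\int\ln^+|z|\D\mu_T(z)\le\ell(T)$.
\item If $P\in\M$ is a projection with $TP=PTP$, then $\mu_T=\tau(P)\mu_{TP}+\tau(1-P)\mu_{(1-P)T}$, where the measures on the right are computed in the corners of $P$ and $1-P$ with normalized traces.
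\end{enumerate}
\end{lemma}

We return to a semifinite trace. We say that $x\in\MD$ has \emph{finite rank} if its range projection has finite trace. These operators form a $*$-ideal in $\MD$, and any finite number of them lie in a common corner of finite trace. Hence $L(1+x)=\tau(\ln|1+x|)$ is defined for $x$ of finite rank, and Lemma \ref{lem_HS}(a) applies to products of operators of this form.

\begin{lemma}\label{lem_subadd}
If $S,T\in\MD$ and $\sigma_\infty(S),\sigma_\infty(T)<1$, then $\ell(ST)\le\ell(S)+\ell(T)<\infty$. Consequently, for every $T\in\MD$ with $\kappa(T)<1$ the limit
\[
\gamma(T)=\lim_{n\to\infty}\tfrac1n\,\ell(T^n)
\]
exists and is finite, and $\gamma(T^m)=m\gamma(T)$.
\end{lemma}

\begin{proof}
Put $V=\max(|S|,1)$ and $W=\max(|T^*|,1)$. Then $V-1$ and $W-1$ have finite rank, and $SV^{-1}$, $W^{-1}T$ and $(VW)^{-1}$ are contractions. Hence
\[
\ell(ST)\le\ell(VW)=L(VW)=L(V)+L(W)=\ell(S)+\ell(T).
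\]
If $\kappa(T)<1$, then $\sigma_\infty(T^n)<1$ for all $n$ from some $n_0$ on. The sequence $(\ell(T^n))_{n\ge n_0}$ is therefore finite and subadditive, and Fekete's lemma applies.
\end{proof}

For $z\in\M$ with $0\le z\le1$ we put
\[
\Phi(z)=-\tau(\ln(1-z))=\sum_{k=1}^\infty\frac{\tau(z^k)}{k}\in[0,\infty].
\]
The function $\Phi$ is increasing, and $\Phi(x^*x)=\Phi(xx^*)$ for contractions $x$. If $z_n\uparrow z$, then $z_n^k\to z^k$ strongly, so $\Phi(z_n)\uparrow\Phi(z)$ by lower semicontinuity of $\tau$.

\begin{definition}
Let $(a_n)$ be a sequence in $\Mt$. Its \emph{almost uniform growth rate} $\rho(a_n)$ is the least $r\in[0,\infty]$ such that for each $\varepsilon>0$ there is a projection $e\in\M$ with $\tau(1-e)<\varepsilon$ and $\limsup_n\|a_ne\|^{1/n}\le r$.
\end{definition}

Since $\tau(1-\bigwedge_ke_k)\le\sum_k\tau(1-e_k)$, countably many conditions of this kind can always be met by a single projection $e$. In particular the least $r$ exists. Clearly $\rho(a_n)<1$ implies $a_n\to0$ a.u.

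\begin{lemma}\label{lem_rho}
Let $(a_n)$ and $(b_n)$ be sequences in $\Mt$.
\begin{enumerate}[\rm(a)]
\item $\rho(a_n+b_n)\le\max(\rho(a_n),\rho(b_n))$.
\item If $b\in\Mt$, then $\rho(a_nb)\le\rho(a_n)$, and $a_n\to0$ a.u.\ implies $a_nb\to0$ a.u.
\item If $S\in\MD$, then $\rho(Sa_n)\le\rho(a_n)$.
\item If $\M$ is a unital von Neumann subalgebra of $\N$, and the trace of $\N$ extends $\tau$, then $\rho(a_n)$ is the same in $\M$ and in $\N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. For $b\in\Mt$ and a projection $p\in\M$, let $b^{-1}[p]$ be the kernel projection of $(1-p)b$. Its complement is equivalent to a subprojection of $1-p$. Hence $\tau(1-b^{-1}[p])\le\tau(1-p)$, and $be=pbe$ for every projection $e\le b^{-1}[p]$.

(b) For $e=b^{-1}[p]\wedge1_{[0,k]}(|b|)$ we have $\|a_nbe\|\le k\|a_np\|$, and $\tau(1-e)$ is small if $\tau(1-p)$ is small and $k$ is large.

(c) Let $\lambda>1$ and $p_n=1_{[0,\lambda^n]}(|S|)$. Then $\sum_{n>N}\tau(1-p_n)\le\ell(S/\lambda^N)/\ln\lambda$, which tends to $0$ as $N\to\infty$. Given a projection $e$, put $e'=e\wedge\bigwedge_{n>N}a_n^{-1}[p_n]$. Then $\|Sa_ne'\|\le\lambda^n\|a_ne\|$ for $n>N$. This proves $\rho(Sa_n)\le\lambda\rho(a_n)$, and $\lambda>1$ was arbitrary.

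(d) This is a standard argument with the trace preserving conditional expectation $\mathbb{E}\colon\N\to\M$. For a projection $e\in\N$ put $e'=1_{[1/2,1]}(\mathbb{E}(e))\in\M$. Then $\tau(1-e')\le2\tau(1-e)$, and $\|ae'\|\le2\|a\mathbb{E}(e)\|\le2\|ae\|$ for $a\in\M$. Applying this to $1_{[0,k]}(|a^*|)a$ and letting $k\to\infty$, we get $\|ae'\|\le2\|ae\|$ for all $a\in\Mt$.
\end{proof}

The next definition isolates the two estimates from which parts (i) and (ii) of Theorem \ref{thm_main} will follow. Here $(T_n)$ may be any sequence in $\Mt$.

\begin{definition}\label{def_regular}
Let $\kappa\ge0$, let $\Lambda\in\Mt$ with $\Lambda\ge\kappa$, and put $P_r=1_{[0,r]}(\Lambda)$. We call $(T_n)$ \emph{regular above $\kappa$ with limit $\Lambda$} if
\begin{equation}\label{eq_regular}
\rho(T_nP_r)\le r\qquad\text{and}\qquad\rho\Bigl(1_{[0,s]}\bigl(|T_n|^{1/n}\bigr)(1-P_r)\Bigr)\le\frac sr
\end{equation}
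whenever $\kappa<s<r$.
\end{definition}

\begin{remark}\label{rem_regular}
Spectral projections are monotone, so by Lemma \ref{lem_rho}(b) it suffices to check \eqref{eq_regular} for rational $s$ and $r$. For the same reason, if $c_n>0$ and $c_n^{1/n}\to c\in(0,\infty)$, then $(c_nT_n)$ is regular above $c\kappa$ with limit $c\Lambda$. Also, $(T_n)$ is regular above each $\kappa'\ge\kappa$, with limit $\max(\Lambda,\kappa')$.
\end{remark}

\begin{lemma}\label{lem_regular}
If $(T_n)$ is regular above $\kappa$ with limit $\Lambda$, then statements {\rm(i)} and {\rm(ii)} of Theorem \ref{thm_main} hold. In particular $\Lambda$ is determined by $(T_n)$ and $\kappa$.
\end{lemma}

\begin{proof}
Write $H_n=|T_n|^{1/n}$ and $\hat H_n=\max(H_n,\kappa)$.

(i) Fix $\varepsilon,\delta>0$, put $r_j=\kappa+j\delta$, and choose $k\ge1$ with $\tau(1-P_{r_k})<\varepsilon$. Let $G_1=P_{r_1}$ and $G_j=P_{r_j}-P_{r_{j-1}}$ for $2\le j\le k$. Then
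\[
(\hat H_n-\Lambda)P_{r_k}=\sum_{j=1}^k(\hat H_n-r_j)G_j+\sum_{j=1}^k(r_j-\Lambda)G_j ,
\]
and the last sum has norm at most $\delta$. We split the $j$th term of the first sum by means of the spectral projections $F^-_{n,j}$, $F_{n,j}$ and $F^+_{n,j}$ of $\hat H_n$ for the intervals
\[
(-\infty,r_j-2\delta],\qquad(r_j-2\delta,r_j+\delta),\qquad[r_j+\delta,\infty).
\]

For $t\ge r_{j+1}$ we have $0\le t-r_j\le r_{j+1}^{1-n}t^n$. Hence $(\hat H_n-r_j)F^+_{n,j}=b_nT_n$ with $\|b_n\|\le r_{j+1}^{1-n}$, and the first inequality in \eqref{eq_regular} gives
\[
\rho\bigl((\hat H_n-r_j)F^+_{n,j}G_j\bigr)\le r_j/r_{j+1}<1 .
\]
Next, $F^-_{n,1}=0$. For $j\ge2$ we have $G_j\le1-P_{r_{j-1}}$ and $F^-_{n,j}\le1_{[0,s]}(H_n)$ with $s=r_{j-1}-\delta/2$. As $\|(\hat H_n-r_j)F^-_{n,j}\|\le r_j$, the second inequality in \eqref{eq_regular} gives
\[
\rho\bigl((\hat H_n-r_j)F^-_{n,j}G_j\bigr)\le s/r_{j-1}<1 .
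\]
Finally, each operator $(\hat H_n-r_j)F_{n,j}G_j$ has norm at most $2\delta$. When $j$ runs through one residue class modulo $3$, these operators have orthogonal ranges and orthogonal supports. Their sum over all $j$ therefore has norm at most $6\delta$.

Altogether there is a projection $e\le P_{r_k}$ with $\tau(1-e)<2\varepsilon$ and $\limsup_n\|(\hat H_n-\Lambda)e\|\le7\delta$. We apply this to the pairs $(2^{-i}\varepsilon,1/i)$, $i\ge1$, and take the infimum of the resulting projections. This proves (i).

(ii) Given $\varepsilon>0$, choose a projection $e$ with $\tau(1-e)<\varepsilon$ such that $e\le P_r$ for some $r$, each $T_ne$ is bounded, and $\limsup_n\|T_nP_re\|^{1/n}\le r$ for all rational $r>\kappa$. Let $0\ne\xi\in e\Hs$. The limit $\theta=\lim_n\|\Lambda^n\xi\|^{1/n}\ge\kappa$ is the largest point in the support of the spectral measure of $\Lambda$ at $\xi$. For rational $r>\theta$ we have $\xi=P_re\xi$, and hence $\limsup_n\|T_n\xi\|^{1/n}\le\theta$. This settles the case $\theta=\kappa$.

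Now let $\kappa<s<r<\theta$, and put $\eta=(1-P_r)\xi\neq0$ and $F_n=1_{[0,s]}(H_n)$. The contractions $F_n(1-P_r)$ tend to $0$ a.u., hence strongly. Thus $F_n\eta\to0$ and $\langle(1-F_n)\xi,\eta\rangle\to\|\eta\|^2$. For large $n$ this yields
\[
\|T_n\xi\|\ge s^n\|(1-F_n)\xi\|\ge\tfrac12s^n\|\eta\|,
\]
so $\liminf_n\|T_n\xi\|^{1/n}\ge\theta$. If $e_j$ is the projection obtained for $\varepsilon=2^{-j}$, then the increasing union of the ranges of $\bigwedge_{j\ge k}e_j$, $k\ge1$, is the required subspace.
\end{proof}

\section{Proof of the main result}\label{sec_proof}

Until the end of the proof of Lemma \ref{lem_brown} we assume that $\alpha=\mathrm{id}$, so that $T_n=T^n$. The general case is then obtained from a crossed product.

The following lemma is the heart of the paper. Its proof follows the pattern of A. Garsia's proof of the maximal ergodic theorem \cite{Gar}: an increasing sequence satisfies a one-step recursion, and one compares the integrals of consecutive terms. The maximum of the partial sums is replaced by a quadratic form of Lyapunov type, and the integral by the logarithm of the determinant.

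\begin{lemma}\label{lem_key}
Let $T\in\MD$ with $\sigma_\infty(T)<1$, and put $D=1-\min(TT^*,1)$. There is an $R\in\M$ with $0\le R\le1$ such that $\|T^nR^{1/2}\|\le1$ for all $n\ge1$ and
\begin{equation}\label{eq_key}
\Phi\bigl(D^{1/2}(1-R)D^{1/2}\bigr)\le2\bigl(\ell(T)-\gamma(T)\bigr).
\end{equation}
In particular, if $q\in\M$ is a projection, $0<c\le1$ and $cq\le1-R$, then
\begin{equation}\label{eq_keyq}
\Phi(c\,qDq)\le2\bigl(\ell(T)-\gamma(T)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $W=\max(|T|,1)$ and $K=TW^{-1}$. Then $W-1$ has finite rank, $L(W)=\ell(T)$ and $KK^*=1-D$. For $n\ge0$ define
\begin{equation}\label{eq_Qn}
X_n=\sum_{k=0}^{n-1}T^{*k}(W^2-1)T^k,\qquad Q_n=1+X_n,\qquad Y_n=1-Q_n^{-1}.
\end{equation}
The $X_n$ form an increasing sequence of positive operators of finite rank in $\MD$. Hence $Q_n^{-1}$ decreases strongly to an operator $R\in\M$ with $0\le R\le1$. Since $W^2-1\ge T^*T-1$, a telescoping sum shows that
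\begin{equation}\label{eq_dominates}
Q_n\ge T^{*n}T^n .
\end{equation}
Thus $\|T^nQ_n^{-1/2}\|\le1$, and $T^nRT^{*n}\le T^nQ_n^{-1}T^{*n}\le1$. This is the first assertion.

We now compute $L(Q_{n+1})$ from the two factorizations
\begin{align*}
Q_{n+1}&=W^2+T^*X_nT=W(1+K^*X_nK)W,\\
1+X_n^{1/2}KK^*X_n^{1/2}&=Q_n-X_n^{1/2}DX_n^{1/2}=Q_n^{1/2}\bigl(1-Y_n^{1/2}DY_n^{1/2}\bigr)Q_n^{1/2}.
\end{align*}
All factors differ from $1$ by operators of finite rank, so Lemma \ref{lem_HS}(a) applies. Moreover $L(1+x^*x)=L(1+xx^*)$ for $x=X_n^{1/2}K$. We obtain
\begin{equation}\label{eq_identity}
L(Q_{n+1})-L(Q_n)=2\ell(T)-\Phi\bigl(D^{1/2}Y_nD^{1/2}\bigr),
\end{equation}
where all terms are finite because $0\le L(Q_n)<\infty$ for every $n$. We have $Q_0=1$, and $L(Q_n)=\ell(Q_n)\ge2\ell(T^n)$ by \eqref{eq_dominates}. Summing \eqref{eq_identity} therefore gives
\[
\frac1n\sum_{k=0}^{n-1}\Phi\bigl(D^{1/2}Y_kD^{1/2}\bigr)\le2\ell(T)-\frac2n\,\ell(T^n).
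\]
As $Y_k\uparrow1-R$, we get \eqref{eq_key} for $n\to\infty$. Finally $\Phi(c\,qDq)=\Phi(c\,D^{1/2}qD^{1/2})$, so \eqref{eq_keyq} follows from the monotonicity of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_max} for $\alpha=\mathrm{id}$]
Since $\ell(T)<\infty$, we have $\sigma_\infty(T)\le1$. Apply Lemma \ref{lem_key} to $S=T/\lambda$, and put $\delta=(1+\lambda)^{-1}$ and $p=1_{[\delta,1]}(R)$. Then $\|S^np\|\le\delta^{-1/2}$, which is the required norm estimate.

Let $h(t)=\min(\max(t,1),\lambda)$. Since $(h(t)-1)(h(t)-\lambda)\le0$,
\[
\delta+(1-\delta)\min\Bigl(\frac{t^2}{\lambda^2},1\Bigr)\le\frac{\lambda+h(t)^2}{\lambda(1+\lambda)}\le\frac{h(t)}{\lambda},\qquad t\ge0 .
\]
Let $q\le1-p$ be a projection of finite trace, and put $G=q-(1-\delta)qDq$. The last inequality shows that $0\le\lambda G\le q\,h(|T^*|)\,q$. With logarithms taken in $q\M q$, it follows that
\[
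\tau(\ln(\lambda G))\le\ell\bigl(h(|T^*|)\bigr)=\ell(T)-\ell(S).
\]
On the other hand $(1-\delta)q\le1-R$, so \eqref{eq_keyq} gives $-\tau(\ln G)=\Phi((1-\delta)qDq)\le2\ell(S)$. Adding the two inequalities, we find
\[
\tau(q)\ln\lambda\le\ell(T)+\ell(S)\le2\ell(T).
\]
By semifiniteness the same bound holds for $1-p$.
\end{proof}

We can now construct the spectral projections of $\Lambda$. For $T\in\MD$ and $r>0$ put
\[
I_r(T)=\{x\in\Mt:\rho(T^nx)\le r\}.
\]
This is an almost uniform version of the subspaces defined by growth conditions in \cite[Section 3]{HS09}. By Lemma \ref{lem_rho}(a) and (b), $I_r(T)$ is a right ideal in $\Mt$. Lemma \ref{lem_rho}(c), applied to $S=T^j$ for $0\le j<m$, shows that
\begin{equation}\label{eq_powers}
I_{r^m}(T^m)=I_r(T),\qquad m\ge1 .
\end{equation}

\begin{lemma}\label{lem_slow}
Let $T\in\MD$. For each $r>\kappa(T)$ there is a unique projection $P_r=P_r(T)\in\M$ with $I_r(T)=P_r\Mt$. These projections satisfy $TP_r=P_rTP_r$, $P_r=\bigwedge_{s>r}P_s$ and
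\begin{equation}\label{eq_codim}
\tau(1-P_r)\le\frac{2\,\ell(T^m/c^m)}{m\ln(r/c)},\qquad0<c<r,\quad m\ge1 .
\end{equation}
Moreover $\tau(1-P_r)$ is finite and tends to $0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Write $I_r=I_r(T)$. Suppose that the right hand side of \eqref{eq_codim} is finite, as it is when $\kappa(T)<c<r$ and $m$ is large. We apply Theorem \ref{thm_max} to $T^m/c^m$ and $\lambda=(r/c)^m$. In view of \eqref{eq_powers}, this gives a projection $p_0\in I_r$ such that $\tau(1-p_0)$ is at most the right hand side of \eqref{eq_codim}.

If the range projection $q$ of an element $x\in I_r$ has finite trace, then $q\in I_r$. Indeed, $xx^*$ then has an inverse $y$ in $q\Mt q$, and $q=x(x^*y)$. Let $\mathcal{P}$ be the set of projections $q\in I_r$ with $q\le1-p_0$. It is upward directed, because $q\vee q'$ is the range projection of $q+q'$. Let $q_0$ be its supremum. There are $q\in\mathcal{P}$ with $\tau(q_0-q)$ arbitrarily small, and $T^nq_0e=T^nqe$ for every projection $e\le1-(q_0-q)$. Hence $q_0\in I_r$, and so $P_r=p_0+q_0$ belongs to $I_r$.

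If $x\in I_r$, then $(1-P_r)x\in I_r$. The range projection of this element lies in $\mathcal{P}$ and is orthogonal to $q_0$, so it is $0$. Thus $I_r=P_r\Mt$. This identity determines $P_r$, which is therefore independent of $c$ and $m$, and \eqref{eq_codim} follows. The choice $m=1$ and a fixed $c>\sigma_\infty(T)$ shows that $\tau(1-P_r)\to0$. The remaining assertions hold because $TP_r\in I_r$ and $I_r=\bigcap_{s>r}I_s$.
\end{proof}

It remains to show that $T$ expands at rate at least $r$ modulo $P_r$. Here we use the term $\gamma(T)$ in Lemma \ref{lem_key}, which was discarded in the proof of Theorem \ref{thm_max}.

\begin{lemma}\label{lem_fast}
Let $T\in\MD$ and $r>\kappa(T)$, and assume that $E=1-P_r$ is not $0$. Then $C=ET=ETE$ is invertible in $(E\M E)^\Delta$, and
\[
\gamma(rC^{-1})=0,\qquad\rho\bigl((C^*)^{-n}\bigr)\le\frac1r .
\]
\end{lemma}

\begin{proof}
Replacing $T$ by $T/r$, we may assume that $r=1>\kappa(T)$. By invariance of $P_1$ we have $ET=ETE$, and hence $C^m=ET^m$. Let $m$ be so large that $\sigma_\infty(T^m)<1$, and let $D$ and $R$ be the operators which Lemma \ref{lem_key} associates with $T^m$. By \eqref{eq_powers} we have $R^{1/2}\in I_1(T^m)=P_1\Mt$, so $E\le1-R$. Put
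\[
G=E-EDE=E\min(T^mT^{*m},1)E .
\]
Then $0\le G\le E$ and $G\le C^mC^{*m}$. With logarithms taken in $E\M E$, the inequality \eqref{eq_keyq} reads
\[
-\tau(\ln G)=\Phi(EDE)\le2\bigl(\ell(T^m)-m\gamma(T)\bigr)<\infty .
\]
Hence $G$ is injective on $E\Hs$, and so is $C^{*m}$. Since $\tau(E)<\infty$, it follows that $G$ and $C$ are invertible in $E\Mt E$. Moreover $|C^{-m}|^2=(C^mC^{*m})^{-1}\le G^{-1}$, so
\begin{equation}\label{eq_defect}
\ell(C^{-m})\le\ell(T^m)-m\gamma(T)\qquad\text{for all large }m .
\end{equation}
In particular $C^{-1}=C^{-m}C^{m-1}$ belongs to $(E\M E)^\Delta$. By the definition of $\gamma(T)$ the right hand side of \eqref{eq_defect} is $o(m)$, so $\gamma(C^{-1})=0$.

Now apply \eqref{eq_codim} with $c=1$ to the operator $B=(C^*)^{-1}$ in the algebra $E\M E$. For each $\lambda>1$ we get
\[
\tau\bigl(E-P_\lambda(B)\bigr)\le\frac{2\,\ell(C^{-m})}{m\ln\lambda}\to0\qquad\text{as }m\to\infty .
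\]
Thus $P_\lambda(B)=E$, that is, $\rho(B^n)\le\lambda$. As $\lambda>1$ was arbitrary, $\rho(B^n)\le1$.
\end{proof}

\begin{lemma}\label{lem_powers_regular}
Let $T\in\MD$. Then $(T^n)$ is regular above $\kappa(T)$, and its limit $\Lambda$ satisfies $1_{[0,r]}(\Lambda)=P_r(T)$ for all $r>\kappa(T)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_slow} the family $(P_r)_{r>\kappa(T)}$ is increasing and right continuous, and $\tau(1-P_r)\to0$. It is therefore the spectral family of an operator $\Lambda\in\Mt$ with $\Lambda\ge\kappa(T)$. The first inequality in \eqref{eq_regular} says that $P_r\in I_r(T)$. For the second we may assume $P_r\neq1$. With $C$ as in Lemma \ref{lem_fast} we have
\begin{equation}\label{eq_factor}
1-P_r=T^{*n}(C^*)^{-n}.
\end{equation}
Since $\|1_{[0,s]}(|T^n|^{1/n})\,T^{*n}\|\le s^n$ and $\rho((C^*)^{-n})\le1/r$, the second inequality follows.
\end{proof}

\begin{lemma}\label{lem_brown}
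If $\tau(1)=1$ and $T\in\MD$, then $\tau(P_r)=\mu_T(\{|z|\le r\})$ for all $r>0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem_HS}(b) and (c), applied to the powers of an operator $S\in\MD$, give $\int\ln^+|z|\D\mu_S(z)\le\gamma(S)$. So $\mu_S$ is concentrated on the closed unit disc if $\gamma(S)=0$, and the same is true in every corner of $\M$.

Assume $P_r\ne0$ and put $A=TP_r$. Let $r<s<c$ and $\varepsilon>0$. Since $\rho(A^n)\le r$, we have $\sigma_\varepsilon(A^n)\le s^n$ for large $n$. For such $n$, Lemma \ref{lem_subadd} gives
\[
\ell(A^n/s^n)=\int_0^\varepsilon\ln^+\frac{\sigma_t(A^n)}{s^n}\D t\le n\varepsilon\ln\frac cs+\ell(A^n/c^n)\le n\Bigl(\varepsilon\ln\frac cs+\ell(A/c)\Bigr).
\]
We divide by $n$ and let $n\to\infty$, $\varepsilon\to0$ and $c\to\infty$, in this order. This shows $\gamma(A/s)=0$ for all $s>r$, so $\mu_A$ is concentrated on $\{|z|\le r\}$. If $P_r\ne1$, then by Lemmas \ref{lem_fast} and \ref{lem_HS}(b) the Brown measure of $C=(1-P_r)T$ is concentrated on $\{|z|\ge r\}$. By Lemma \ref{lem_HS}(d) we have in all cases
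\[
\mu_T(\{|z|<r\})\le\tau(P_r)\le\mu_T(\{|z|\le r\}),
\]
and the lemma follows from the right continuity of $r\mapsto\tau(P_r)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_max}]
Let $\alpha$ be arbitrary. We first make it inner by the usual construction. The tracial inductive limit $\M_\infty$ of $\M\xrightarrow{\alpha}\M\xrightarrow{\alpha}\cdots$ contains $\M$ as its first term, and $\alpha$ extends to a trace preserving automorphism of $\M_\infty$. The crossed product $\N=\M_\infty\rtimes\mathbb{Z}$ has a normal faithful semifinite trace extending $\tau$, and it contains a unitary $u$ with $\alpha(x)=u^*xu$ for $x\in\M$. Put $S=uT\in\N^\Delta$. Then
\[
S^n=u^nT_n,\qquad|S^n|=|T_n|,\qquad\kappa(S)=\kappa .
\]

For $y\in\Mt$ we have $S^{*k}yS^k=T_k^*\alpha^k(y)T_k\in\Mt$. Hence the operators \eqref{eq_Qn} formed from $S/\lambda$ lie in $\Mt$, and the projection $p$ constructed above for $S$ lies in $\M$. This proves Theorem \ref{thm_max}.

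By Lemma \ref{lem_powers_regular}, the sequence $(T_n)$ is regular above $\kappa$ in $\N$, with a limit $\Lambda$ whose spectral projections are $P_r=P_r(S)$. By Lemma \ref{lem_regular}, $\Lambda$ is a limit in measure of elements of $\Mt$, so $\Lambda\in\Mt$. Lemma \ref{lem_rho}(d) now shows that
\begin{equation}\label{eq_main_regular}
(T_n)\text{ is regular above $\kappa$ in $\M$ with limit }\Lambda ,
\end{equation}
and Lemma \ref{lem_regular}, applied in $\M$, gives (i) and (ii). For $c>\sigma_\infty(T)$, Fatou's lemma and Lemma \ref{lem_subadd} give
\[
\ell(\Lambda/c)\le\liminf_{n\to\infty}\tfrac1n\,\ell(T_n/c^n)\le\ell(T/c)<\infty ,
\]
so $\Lambda\in\MD$. Part (iii) follows from Lemma \ref{lem_slow} on multiplying $SP_r=P_rSP_r$ by $u^*$ from the left. Part (iv) is Lemma \ref{lem_brown}.
\end{proof}

We record the answer to the question in \cite{HM} in the notation used there, where $\dot\phi(\mu)$ is the image of a measure $\mu$ under a map $\phi$. The second statement is the conjecture in \cite[Section 2.4]{DSZ}.

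\begin{corollary}\label{cor_HM}
Let $\tau(1)=1$, $\phi_n(x)=x^{1/n}$ and $\psi(z)=|z|^2$. For every $T\in\MD$,
\[
\dot\phi_n\bigl(\mu_{(T^*)^nT^n}\bigr)\to\dot\psi(\mu_T)\quad\text{weakly}.
\]
Moreover $\mu_T=\delta_0$ if and only if $|T^n|^{1/n}\to0$ in measure.
\end{corollary}

\begin{proof}
By Theorem \ref{thm_main}(i), $|T^n|^{1/n}\to\Lambda$ in measure, and hence in distribution. By (iv), the distribution of $\Lambda$ is the image of $\mu_T$ under $z\mapsto|z|$.
\end{proof}

\begin{remark}
By the proof of Lemma \ref{lem_brown}, $P_r$ splits the Brown measure along the disc $\{|z|\le r\}$, so it is a Haagerup--Schultz projection. For unbounded $T$ such projections were constructed in \cite{DSZ} after passing to a larger algebra, whereas $P_r$ lies in $\M$.

If $T$ is bounded, then $P_r\Hs$ is the closure of $\{\xi:\limsup_n\|T^n\xi\|^{1/n}\le r\}$. One inclusion holds because $\rho(T^nP_r)\le r$. For the other, let $\xi$ be in this set and $s>r$. The adjoint of \eqref{eq_factor}, with $s$ in the place of $r$, gives $\|e(1-P_s)\xi\|\le\|(C^*)^{-n}e\|\,\|T^n\xi\|$, and this tends to $0$ for projections $e$ with $\tau(1-e)$ arbitrarily small. Hence $\xi\in P_s\Hs$ for all $s>r$. In particular $P_r\Hs$ is hyperinvariant. Applied to a translate of $T$, this recovers the result of \cite{HS09} that $T$ has a non-trivial hyperinvariant subspace whenever $\mu_T$ is not a Dirac measure.
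\end{remark}

\section{Further forms of the limit theorem}\label{sec_further}

In this section we turn to the usual setting of Oseledets' theorem. Let $\Hs$ be separable, let $f$ be an ergodic measure preserving transformation of a standard probability space $(X,m)$, and let $A\colon X\to\M$ be strongly measurable. We put
\[
A_n(x)=A(f^{n-1}x)\cdots A(fx)A(x).
\]

\begin{theorem}\label{thm_random}
Assume that
\begin{equation}\label{eq_moment}
\int_X\int_0^1\ln^+\sigma_t(A(x))\D t\D m(x)<\infty ,
\end{equation}
and put $\kappa=\exp\int_X\ln\sigma_\infty(A(x))\D m(x)\in[0,\infty)$. Then for almost every $x$ the sequence $(A_n(x))$ is regular above $\kappa$ with some limit $\Lambda(x)\in\Mt$. In particular statements {\rm(i)} and {\rm(ii)} of Theorem \ref{thm_main} hold for $A_n(x)$ and $\Lambda(x)$.
\end{theorem}

\begin{proof}
Let $\N=L^\infty(X,m)\mathbin{\bar\otimes}\M$ with the product trace, and let $\alpha(a)=a\circ f$. Self-adjoint operators affiliated with $\N$ decompose over $X$, and their spectral projections are computed fibrewise, see \cite[Section 4]{DNSZ}.

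Fix an integer $k\ge1$ and put $g_k(x)=\sigma_k(A(x))+1/k$. By \eqref{eq_moment} the function $\ln g_k$ is integrable. Let $T$ be the operator affiliated with $\N$ whose fibres are $A(x)/g_k(x)$. Then
\[
\ell(T)=\int_X\int_0^k\ln^+\frac{\sigma_t(A(x))}{g_k(x)}\D t\D m(x)\le k\ln k+k\int_X\int_0^1\ln^+\sigma_t(A(x))\D t\D m(x)<\infty .
\]
Hence $T\in\N^\Delta$ and $\sigma_\infty(T)\le1$. By \eqref{eq_main_regular} and Remark \ref{rem_regular}, $(T_n)$ is regular above $1$ in $\N$. Its limit is measurable, so almost every fibre of the limit lies in $\Mt$.

Growth rates pass to almost every fibre. Indeed, suppose that $\rho(a_n)\le r$ in $\N$, and choose corresponding projections $e_j$ with $\int_X\tau(1-e_j(x))\D m(x)<2^{-j}$. For almost every $x$ we then have $\tau(1-e_j(x))\to0$ and $\|a_n(x)e_j(x)\|\le\|a_ne_j\|$ for all $n$ and $j$. Thus $\rho(a_n(x))\le r$. We apply this to \eqref{eq_regular} with rational $s$ and $r$, and conclude that
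\[
T_n(x)=A_n(x)\prod_{i=0}^{n-1}g_k(f^ix)^{-1}
\]
is regular above $1$ for almost every $x$. By Birkhoff's theorem and Remark \ref{rem_regular}, $(A_n(x))$ is almost surely regular above $\kappa_k=\exp\int_X\ln g_k\D m$, with some limit $\Lambda_k(x)$.

By monotone convergence $\kappa_k\downarrow\kappa$, and by uniqueness of the limit $\Lambda_k(x)=\max(\Lambda_{k+1}(x),\kappa_k)$. For $r>\kappa$ the projection $1_{[0,r]}(\Lambda_k(x))$ is therefore the same for all $k$ with $\kappa_k<r$. These projections form the spectral family of an operator $\Lambda(x)\ge\kappa$ in $\Mt$, and they satisfy \eqref{eq_regular}.
\end{proof}

The first conjecture in \cite{BHL} concerns logarithms, for which we need one more lemma.

\begin{lemma}\label{lem_log}
If $b_n,b\in\Mt$ are positive and $b_n\to b$ a.u., then $\ln^+b_n\to\ln^+b$ a.u.
\end{lemma}

\begin{proof}
If $a_n\to a$ and $c_n\to c$ a.u., and $\sup_n\|a_n\|<\infty$, then
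\begin{equation}\label{eq_product}
a_nc_n-ac=a_n(c_n-c)+(a_n-a)c\to0\quad\text{a.u.}
\end{equation}
by Lemma \ref{lem_rho}(b). Hence the functions $g\in C_0([0,\infty))$ with $g(b_n)\to g(b)$ a.u.\ form an algebra, and this algebra is uniformly closed. It contains $t\mapsto(1+t)^{-1}$, because
\[
(1+b_n)^{-1}-(1+b)^{-1}=(1+b_n)^{-1}(b-b_n)(1+b)^{-1}.
\]
By the Stone--Weierstrass theorem it contains $g(t)=t^{-1}\ln^+t$, where $g(0)=0$. Now apply \eqref{eq_product} to $a_n=g(b_n)$ and $c_n=b_n$.
\end{proof}

\begin{corollary}\label{cor_BHL}
Assume that each $A(x)$ is invertible in $\M$ and that $\int_X\|\ln|A(x)|\|_p\D m(x)<\infty$ for some $p\in[1,\infty)$. Then for almost every $x$ the sequence $\frac1n\ln|A_n(x)|$ converges almost uniformly. If $\tau$ is finite, its limit is $\ln\Lambda(x)$, and there is an essentially dense subspace $\Hs_x$ such that
\[
\lim_{n\to\infty}\|A_n(x)\xi\|^{1/n}=\lim_{n\to\infty}\|\Lambda(x)^n\xi\|^{1/n},\qquad\xi\in\Hs_x .
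\]
\end{corollary}

For $p=2$, finite $\tau$ and $\Hs=L^2(\M,\tau)$ these statements are \cite[Conjectures 1 and 2]{BHL}.

\begin{proof}
Put $A'(x)=(A(x)^*)^{-1}$. Then $A_n'(x)=(A_n(x)^*)^{-1}$ and $|A_n'(x)|=|A_n(x)|^{-1}$. For $a=A(x)$ and for $a=A'(x)$ we have
\[
\int_0^1\ln^+\sigma_t(a)\D t\le\Bigl(\int_0^\infty\bigl(\ln^+\sigma_t(a)\bigr)^p\D t\Bigr)^{1/p}\le\|\ln|A(x)|\|_p ,
\]
and in particular $\sigma_\infty(a)\le1$ almost surely. So Theorem \ref{thm_random} applies to $A$ and $A'$, with thresholds $\kappa,\kappa'\le1$ and limits $\Lambda(x),\Lambda'(x)$. With $H_n=|A_n(x)|^{1/n}$, Lemma \ref{lem_log} gives
\[
\ln H_n=\ln^+\max(H_n,\kappa)-\ln^+\max(H_n^{-1},\kappa')\to\ln^+\Lambda(x)-\ln^+\Lambda'(x)\quad\text{a.u.}
\]
If $\tau$ is finite, then $\kappa=\kappa'=0$. Since multiplication is continuous in measure, $\Lambda'(x)=\Lambda(x)^{-1}$, so the limit is $\ln\Lambda(x)$. The last assertion is statement (ii) with $\kappa=0$.
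\end{proof}

We return to the setting of Theorem \ref{thm_main}. When the dynamics is invertible, each $P_r$ has an invariant complement. As in the theorem of G. Froyland, S. Lloyd and A. Quas for matrices \cite{FLQ}, the operator $T$ need not be invertible.

\begin{proposition}\label{prop_splitting}
Let $\alpha$ be an automorphism, $T\in\MD$ and $r>\kappa$. There is a projection $U_r\in\M$ such that $P_r\wedge U_r=0$, $P_r\vee U_r=1$, and the range projection of $TU_r$ is $\alpha(U_r)$.
\end{proposition}

\begin{proof}
Let $S=uT$ be as in the proof of Theorem \ref{thm_main}. We have $\kappa(S^*)=\kappa$, and we put $U_r=1-P_r(S^*)$. Since $S^nS^{*n}=\alpha^{-n}(T_nT_n^*)$ lies in $\Mt$, Lemmas \ref{lem_powers_regular} and \ref{lem_regular} show that $U_r\in\M$. By Lemma \ref{lem_fast} for $S^*$, the operator $SU_r=U_rSU_r$ has an inverse $B_r$ in the corner of $U_r$, and $\rho(B_r^n)\le1/r$. In particular the range projection of $TU_r=u^*SU_r$ is $u^*U_ru=\alpha(U_r)$.

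Let $s>r$ and $G=P_r\wedge U_s$. Then $G=B_s^nS^nP_rG$, so for every $\varepsilon>0$
\[
\sigma_{2\varepsilon}(G)\le\sigma_\varepsilon(B_s^n)\,\sigma_\varepsilon(S^nP_r)\to0\qquad\text{as }n\to\infty .
\]
Hence $G=0$, and therefore $\tau(P_r\wedge U_r)\le\tau(U_r-U_s)$. The right hand side tends to $0$ as $s\downarrow r$, by Lemma \ref{lem_slow}. Thus $P_r\wedge U_r=0$. Exchanging $S$ and $S^*$ gives $(1-U_r)\wedge(1-P_r)=0$, that is, $P_r\vee U_r=1$.
\end{proof}

\section{Examples}\label{sec_examples}

We close with the case of the usual trace on $B(\Hs)$, and with examples which show that neither the threshold $\kappa$, nor the exceptional projections, nor the moment condition can be dispensed with.

\begin{example}
Let $\M=B(\Hs)$ with the usual trace. Then $\MD=\M$, almost uniform convergence is norm convergence, and $\kappa(T)$ is the essential spectral radius. So $\max(|T^n|^{1/n},\kappa(T))$ converges in norm for every bounded operator $T$. The case $\kappa(T)=0$ is the subject of \cite{Nay,BB,NS26}, which treat matrices, compact operators and Riesz operators. If the operators $A(x)$ in Theorem \ref{thm_random} are compact, then $\kappa=0$, condition \eqref{eq_moment} says that $\ln^+\|A\|$ is integrable, and we recover the limit theorems of Oseledets and Ruelle.
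\end{example}

\begin{example}
Let $T$ be a square matrix with singular values $s_1,\dots,s_N$, and let $\lambda>1$. By Theorem \ref{thm_max} there is a subspace of codimension at most $2\sum_i\ln^+s_i/\ln\lambda$ on which
\[
\|T^n\xi\|\le\sqrt{1+\lambda}\;\lambda^n\|\xi\|\qquad\text{for all }n\ge1 .
\]
The constant depends neither on $N$ nor on the angles between the eigenvectors. The matrices $T=c1$ with $c\downarrow\lambda$ show that the bound on the codimension is optimal up to the factor $2$.
\end{example}

\begin{example}
This example is of the same kind as the one of D. Voiculescu in \cite[Example 8.4]{HS09}. Let $(\xi_k)$ be the standard basis of $\ell^2(\mathbb{N})$ and let $T\xi_k=w_k\xi_{k+1}$. Choose the weights $w_k\in\{1,2\}$ in longer and longer blocks, so that $(w_1\cdots w_n)^{1/n}$ has lower limit $1$ and upper limit $2$. Then $\kappa(T)=2$ and $|T^n|^{1/n}\xi_1=(w_1\cdots w_n)^{1/n}\xi_1$. Hence for no $c<\kappa(T)$ does $\max(|T^n|^{1/n},c)$ converge, even weakly.
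\end{example}

\begin{example}
Let $\M=\bigoplus_{k\ge1}M_k(\mathbb{C})$ act on $\bigoplus_k\mathbb{C}^k$, with any normal faithful tracial state, and let $T$ be the direct sum of the nilpotent Jordan blocks. Then $\Lambda=0$, but $\|T^n\|=1$ for all $n$. If $\eta_k$ is the cyclic basis vector of the $k$th block and $\xi=(\eta_k/k)_k$, then $\|T^n\xi\|\ge1/(n+1)$. So in Theorem \ref{thm_main} one cannot ask for norm convergence in (i), or for all vectors in (ii). Commutative examples with these properties are given in \cite[Section 2]{BHL}.
\end{example}

\begin{example}
Let $\mu$ be any probability measure on $[0,\infty)$ with $\int\ln^+t\D\mu(t)=\infty$. Put $a=\mu([1,\infty))$ and $\nu=a^{-1}\mu|_{[1,\infty)}$. Let $X$ be the disjoint union of $[1,\infty)^{\mathbb{Z}}$, with the measure $a\,\nu^{\otimes\mathbb{Z}}$, and $[0,1)$, with the measure $\mu|_{[0,1)}$. Let $\alpha$ be the automorphism of $L^\infty(X)$ given by the shift on the first part and by the identity on the second. Let $T$ be the zeroth coordinate on the first part and the identity function on the second. Then $T$ has distribution $\mu$, and by the strong law of large numbers $|T_n|^{1/n}\to\infty$ on a set of measure $a>0$. The same is true of $|S^n|^{1/n}$ for the operator $S=uT$ in the crossed product. Thus $\tau(\ln^+|T|)<\infty$ is the weakest condition on the distribution of $|T|$ under which Theorem \ref{thm_main} holds for finite traces.
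\end{example}

\begin{thebibliography}{99}

\bibitem{BB} Bhat, B.V.R., Bala, N.: Nayak's theorem for compact operators. arXiv:2408.16994 (2024)

\bibitem{BHL} Bowen, L., Hayes, B., Lin, Y.F.: A multiplicative ergodic theorem for von Neumann algebra valued cocycles. Comm. Math. Phys. \textbf{384} (2021). arXiv:2006.13293

\bibitem{DNSZ} Dykema, K., Noles, J., Sukochev, F., Zanin, D.: On reduction theory and Brown measure for closed unbounded operators. J. Funct. Anal. \textbf{271} (2016). arXiv:1509.03362

\bibitem{DSZ} Dykema, K., Sukochev, F., Zanin, D.: An upper triangular decomposition theorem for some unbounded operators affiliated to $\mathrm{II}_1$-factors. Israel J. Math. \textbf{222} (2017). arXiv:1509.03358

\bibitem{FK} Fack, T., Kosaki, H.: Generalized $s$-numbers of $\tau$-measurable operators. Pacific J. Math. \textbf{123}, 269--300 (1986)

\bibitem{FLQ} Froyland, G., Lloyd, S., Quas, A.: Coherent structures and isolated spectrum for Perron--Frobenius cocycles. Ergodic Theory Dynam. Systems \textbf{30}, 729--756 (2010)

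\bibitem{Gar} Garsia, A.M.: A simple proof of E. Hopf's maximal ergodic theorem. J. Math. Mech. \textbf{14}, 381--382 (1965)

\bibitem{HM} Haagerup, U., M\"oller, S.: The law of large numbers for the free multiplicative convolution. In: Operator Algebra and Dynamics, Springer Proc. Math. Stat. \textbf{58}, 157--186 (2013)

\bibitem{HS07} Haagerup, U., Schultz, H.: Brown measures of unbounded operators affiliated with a finite von Neumann algebra. Math. Scand. \textbf{100}, 209--263 (2007)

\bibitem{HS09} Haagerup, U., Schultz, H.: Invariant subspaces for operators in a general $\mathrm{II}_1$-factor. Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109}, 19--111 (2009)

\bibitem{HR} Hong, G., Ricard, \'E.: Failure of almost uniform convergence for noncommutative martingales. arXiv:2402.08560 (2024)

\bibitem{KM} Karlsson, A., Margulis, G.A.: A multiplicative ergodic theorem and nonpositively curved spaces. Comm. Math. Phys. \textbf{208}, 107--123 (1999)

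\bibitem{Nay} Nayak, S.: A stronger form of Yamamoto's theorem on singular values. Linear Algebra Appl. \textbf{679}, 231--245 (2023)

\bibitem{NS25} Nayak, S., Shekhawat, R.: On the Jordan--Chevalley--Dunford decomposition of operators in type I Murray--von Neumann algebras. arXiv:2506.17227 (2025)

\bibitem{NS26} Nayak, S., Shekhawat, R.: On the convergence of the normalized power sequence of Riesz operators. arXiv:2606.13743 (2026)

\bibitem{Ose} Oseledets, V.I.: A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems. Trans. Moscow Math. Soc. \textbf{19}, 197--231 (1968)

\bibitem{Rue} Ruelle, D.: Characteristic exponents and invariant manifolds in Hilbert space. Ann. of Math. (2) \textbf{115}, 243--290 (1982)

\bibitem{Tuc} Tucci, G.H.: Limits laws for geometric means of free random variables. Indiana Univ. Math. J. \textbf{59}, 1--13 (2010)

\bibitem{Yea} Yeadon, F.J.: Ergodic theorems for semifinite von Neumann algebras. I. J. London Math. Soc. (2) \textbf{16}, 326--332 (1977)

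\end{thebibliography}

\end{document}
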